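\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\partial}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Push}{\operatorname{Push}}
\newcommand{\sep}{\operatorname{sep}}

\begin{document}

\title[Symplectomorphisms of contractible Stein surfaces]{Contractible Stein surfaces with large symplectic mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

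\begin{abstract}
We construct contractible Stein surfaces whose compactly supported symplectic mapping class group contains a free group of infinite rank. These mapping classes are topologically trivial, and there are no Lagrangian spheres along which to twist. In the boundary of each of these Stein surfaces we find a Legendrian knot with infinitely many Lagrangian disk fillings that are topologically isotopic and pairwise not Hamiltonian isotopic. We also obtain Stein surfaces homotopy equivalent to the 2-sphere with infinitely many Hamiltonian isotopy classes of smoothly isotopic Lagrangian spheres, answering a question of Casals and Ng, and likewise for exact tori. The symplectomorphisms arise by moving the singular fiber of a conic bundle along commutators of loops around knot surgery regions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

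The purpose of this article is to show that a contractible Stein surface can have a very large symplectic mapping class group. Gromov proved that the group of compactly supported symplectomorphisms of $\C^2$ is contractible. For the contractible Stein surfaces studied here, the corresponding group of path components contains a free group of infinite rank. To our knowledge, no contractible Stein surface was previously known to have even one non-trivial compactly supported symplectic mapping class. The same construction produces infinite families of Lagrangian disks, spheres and tori in Stein surfaces with the smallest homology that the questions allow.

Two elementary observations drive the argument. First, the monodromy at infinity created by moving the singular fiber of a conic bundle is a gauge transformation of a circle bundle, and so it disappears along commutators. Second, knot surgery along a fiber is invisible to homology, but a holomorphic strip cannot cross the surgered region.

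\subsection{Context}
Symplectic mapping class groups have been computed for a few Stein surfaces, among them $\C^2$ \cite{Gromov} and the Milnor fibers of type $A_n$ \cite{Evans,Wu}, where they are generated by Dehn twists. A parallel line of work concerns Lagrangian fillings of Legendrian links. Casals and Gao \cite{CasalsGao} found the first links in the standard $3$-sphere with infinitely many fillings. Casals and Ng \cite{CasalsNg} then detected this phenomenon with Floer theory, by showing that certain Legendrian loops have monodromy of infinite order, and they asked how little topology is needed for it to occur. We contribute to these topics in three ways.

(i) Besides Dehn twists, the known symplectomorphisms in dimension four include fibered twists, ball-swappings \cite{LiWu}, the elliptic twists of Shevchishin and Smirnov \cite{ShevchishinSmirnov}, and the Lagrangian translations and nodal slide recombinations of Hacking and Keating \cite{HackingKeating}. The last of these are the closest relatives of our maps. The examples in those works have non-zero second homology. Our maps are supported in an open subset whose homology dies in the ambient Stein surface, and the point is that they nevertheless survive.

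(ii) The fillings in \cite{CasalsGao,CasalsNg} have positive genus, and infinite families of planar fillings of links were later found by Capovilla-Searle \cite{Capovilla}. Li and Tange \cite{LiTange} gave knots with arbitrarily large finite collections of Lagrangian disks. Casals and Ng \cite[Section 1.2]{CasalsNg} posed the problem of finding a Legendrian knot with infinitely many smoothly isotopic disk fillings. We find infinitely many topologically isotopic ones, in a contractible Stein domain in place of the ball.

(iii) For each $g\geq2$, Casals and Ng constructed a Stein surface homotopy equivalent to $S^2$ with infinitely many Hamiltonian isotopy classes of exact Lagrangian surfaces of genus $g$. For $g=1$ their example is homotopy equivalent to $S^2\vee S^2$. The case of smoothly isotopic spheres is raised in a footnote to the problem just mentioned; Seidel's knotted spheres \cite{SeidelKnotted,SeidelGraded} require $b_2\geq2$. We settle both remaining genera.

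\subsection{Main Results}
Let $K_1,\ldots,K_n\subset S^3$ be non-trivial fibered knots, for instance trefoils, and let $M$ be the exterior of their connected sum. In Section \ref{sec:domains} we describe a contractible Stein domain
$$W=W(K_1,\ldots,K_n),$$
obtained from $M\times[-1,1]$ by attaching a $2$-handle along a meridian. Manifolds of this form were used by Gompf \cite{Gompf} to construct corks of infinite order. Stein structures on them appear in \cite{Teng} for Gompf's basic example and, through a mapping torus construction like the one below, in \cite{FourSpheres}. What is new here is their symplectic topology.

We write $\widehat W$ for the completion of $W$, and $\Symp_c(\widehat W)$ for its group of compactly supported symplectomorphisms. All Hamiltonian isotopies are compactly supported in the completion. Let $F_n$ be the free group of rank $n$, and recall that $[F_n,F_n]$ is free of infinite rank when $n\geq2$.

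\begin{thm}\label{thm:main}
Let $n\geq2$. For the contractible Stein domain $W=W(K_1,\ldots,K_n)$ there is an injective homomorphism
$$[F_n,F_n]\longrightarrow\pi_0\Symp_c(\widehat W).$$
Every class in its image is isotopic to the identity through compactly supported homeomorphisms.
\end{thm}

A contractible $4$-manifold contains no Lagrangian sphere or projective plane, so Dehn twists play no role here. We detect these mapping classes by their action on Lagrangian disks.

\begin{thm}\label{thm:disks}
Let $n\geq1$. There is a Legendrian knot $\La\subset\dd W$ with Lagrangian disk fillings $D_\gamma\subset W$, indexed by $\gamma\in F_n$, such that:
\begin{itemize}
\item[(i)] $D_\gamma$ and $D_{\gamma'}$ are Hamiltonian isotopic only if $\gamma=\gamma'$;
\item[(ii)] $D_\gamma$ and $D_{\gamma'}$ are topologically isotopic relative to $\dd W$ if $\gamma'\gamma^{-1}\in[F_n,F_n]$;
\item[(iii)] there is a Legendrian loop based at $\La$ under which the Hamiltonian isotopy class of every $D_\gamma$ has an infinite orbit.
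\end{itemize}
\end{thm}

Small variations of $W$ give closed Lagrangian surfaces.

\begin{cor}\label{cor:closed}
For $g\in\{0,1\}$ there is a Stein domain $X_g$, homotopy equivalent to $S^2$, that contains infinitely many closed embedded exact Lagrangian surfaces of genus $g$ which generate $H_2(X_g;\Z)$, are smoothly isotopic, and are pairwise not Hamiltonian isotopic. The domain $X_1$ contains no Lagrangian sphere.
\end{cor}

Together with \cite{CasalsNg}, this gives such Stein surfaces in every genus. Theorem \ref{thm:main} can also be transplanted without changing the homotopy type of the host.

\begin{cor}\label{cor:universal}
Every connected $4$-dimensional Stein domain is, up to deformation, a subdomain and a deformation retract of a Stein domain $X$ for which $\pi_0\Symp_c(\widehat X)$ contains a free group of infinite rank consisting of topologically trivial classes.
\end{cor}

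\begin{remark}\label{rmk:limits}
Theorem \ref{thm:disks} does not solve the disk problem of \cite{CasalsNg} as it was posed. That problem concerns the standard ball, and we do not know whether our disks are smoothly isotopic. Neither do we know whether the classes in Theorem \ref{thm:main} are smoothly trivial; see Section \ref{ssec:remarks}.\hfill$\Box$
\end{remark}

{\bf Organization.} Section \ref{sec:domains} introduces the Stein domains and their Lagrangian surfaces. Section \ref{sec:Floer} proves the lower bound on Floer homology on which all our results rest, and Section \ref{sec:maps} constructs the symplectomorphisms. The two theorems are proven in Section \ref{sec:proofs} and the corollaries in Section \ref{sec:cors}.

\section{Stein Domains from Fibered Knots}\label{sec:domains}

In this section we construct Liouville domains $W_{m,r}$, for $m\in\{1,2\}$ and $r\in\{0,1\}$. The domain $W$ of the introduction is $W_{1,0}$. Our Liouville domains have corners, and the Liouville field $Z$ points out of each boundary face. We use freely that deformation equivalent Liouville domains have completions that are exact symplectomorphic, by a map that is cylindrical at infinity; see \cite[Chapter 11]{CE}.

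\subsection{A conic bundle}\label{ssec:conic}
Set $\Delta=\{|z|\leq4\}$ and $\Delta_0=\{|z|\leq1\}$. Choose distinct points $p_1,\ldots,p_m$ with $|p_j|=3$, let $q(z)=\prod_j(z-p_j)$, and consider
$$E=\{(x,y,z)\in\C^2\times\Delta:\ xy=q(z),\ |h|\leq1\},\qquad h=\tfrac12(|x|^2-|y|^2).$$
Let $\pi:E\to\Delta$ be the coordinate $z$. The circle acts by $(e^{i\theta}x,e^{-i\theta}y,z)$, with generator $\dd_\theta$ and fixed points $o_j=(0,0,p_j)$. The orbit map is $(\pi,h):E\to\Delta\times[-1,1]$, and it is a principal circle bundle away from the points $(p_j,0)$.

\begin{lemma}\label{lem:invariant}
Let $\la$ be an invariant $1$-form with $\la(\dd_\theta)=h$, defined on an invariant region without fixed points. Then $\iota_{\dd_\theta}d\la=-dh$, and $d\la$ restricts on each level of $h$ to the pullback of a $2$-form $\sigma_h$ on the base. The form $d\la$ is symplectic if and only if every $\sigma_h$ is non-degenerate, and in that case $dh(Z)=h$.
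\end{lemma}

\begin{proof}
In a local trivialization, $\la=h\,d\theta+\beta_h+a_h\,dh$, where $\beta_h$ and $a_h$ are families of $1$-forms and functions on the base. Hence
$$d\la=dh\wedge(d\theta+\dd_h\beta_h-da_h)+d\beta_h,$$
so that $\sigma_h=d\beta_h$ and $(d\la)^2=2\,dh\wedge d\theta\wedge\sigma_h$. Finally, $dh(Z)=d\la(Z,\dd_\theta)=\la(\dd_\theta)=h$.
\end{proof}

In the notation of this proof, the projection $Y=\pi_*Z$ satisfies
\begin{equation}\label{eq:Y}
\iota_Y\sigma_h=\beta_h-h(\dd_h\beta_h-da_h).
\end{equation}

Let $\la_0=-d\big(\tfrac14(|x|^2+|y|^2)\big)\circ i$, so that $\la_0(\dd_\theta)=h$, and let $\la_\Delta=-d(\tfrac14|z|^2)\circ i$. Over $\{|z|<3\}$ the function $\theta=\arg x$ trivializes $E$, with fiber the annulus $[-1,1]_h\times S^1_\theta$. Choose a function $\chi$ on $\Delta$ which is $0$ near $\Delta_0$ and $1$ near $\{|z|\geq2\}$, and define
$$\la_E=\chi\la_0+(1-\chi)h\,d\theta+\kappa\,\pi^*\la_\Delta.$$
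We fix $\kappa$ so large that the following two properties hold.

\begin{itemize}
\item[(a)] Over $\{|z|\leq2\}$ and near $\dd\Delta$, the form $d\la_E$ is symplectic. The function $|z|$ increases along $Z$ over $\{1\leq|z|\leq2\}$ and near $\dd\Delta$. Indeed, $\beta_h-\kappa\la_\Delta$ and $a_h$ do not depend on $\kappa$, so \eqref{eq:Y} shows that $Y$ approaches the radial Liouville field as $\kappa\to\infty$.

\item[(b)] Over $\{|z|\geq2\}$, the field $Z$ is the gradient of the strictly plurisubharmonic function $f=\tfrac14(|x|^2+|y|^2+\kappa|z|^2)$. Its only zeros there are the $o_j$, and they are non-degenerate of index $2$. Indeed, a zero lies in $\{h=0\}$, where $f=\tfrac12|q(z)|+\tfrac\kappa4|z|^2$. For large $\kappa$, this function has no critical point with $|z|\geq2$ and $q(z)\neq0$. At $o_j$, the quadratic part of $f$ in the coordinates $(x,y)$ is $\tfrac14(|x|^2+|y|^2)+\tfrac\kappa2\operatorname{Re}(\bar p_jxy/q'(p_j))$.
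\end{itemize}

\subsection{Knot surgery along fibers}\label{ssec:surgery}
Let $S_i$ be the fiber surface of $K_i$, with a Liouville form $\la_i$. Represent the monodromy by a diffeomorphism $\varphi_i$ which preserves $d\la_i$ and is the identity near $\dd S_i$. Its mapping torus $M_i$ is the exterior of $K_i$, and the circles $\{\mathrm{pt}\}\times S^1\subset\dd M_i$ are meridians.

Choose disjoint closed disks $B_1,\ldots,B_n$ in the interior of $\Delta_0$, and one further disk $B_0$ if $r=1$. Let $\Sigma\subset\Delta$ be the complement of the interiors of all these disks. Let $F$ be the surface obtained from $\Sigma\cap\Delta_0$ by gluing $S_i$ to $\dd B_i$ for $1\leq i\leq n$. Prescribe the form $\kappa\la_\Delta$ near $\dd\Delta_0$ and, if $r=1$, a fixed Liouville collar at the boundary component $\dd B_0$ of $F$. For small $\e>0$, these forms and the forms $\e\la_i$ on $S_i$ extend to a Liouville form $\la_F$ on $F$. To see this, extend the area form with the total area dictated by Stokes' theorem, and then extend the primitive.

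Let $\varphi:F\to F$ equal $\varphi_i$ on $S_i$ and the identity elsewhere. Set
$$M=F\times[0,2\pi]/(s,2\pi)\sim(\varphi(s),0),\qquad U=M\times[-1,1]_h.$$
Choose a function $\nu:[0,2\pi]\to[0,1]$ which is $0$ near $0$ and $1$ near $2\pi$, and define
$$\la_U=\la_\theta+h\,d\theta,\qquad\la_\theta=\la_F+\nu(\theta)(\varphi^*\la_F-\la_F).$$
This form has symplectic differential. If $Y_\theta$ is the Liouville field of $\la_\theta$ on $F$, the Liouville field of $\la_U$ is $Y_\theta+(h+\dot\la_\theta(Y_\theta))\dd_h$. The term $\dot\la_\theta(Y_\theta)$ is supported in the $S_i$ and is proportional to $\e$. Thus $U$ is a Liouville domain when $\e$ is small.

\begin{definition}
The Liouville domain $(W_{m,r},\la)$ is obtained from $(E,\la_E)$ by replacing $\pi^{-1}(\Delta_0)$ with $(U,\la_U)$. We write $\omega=d\la$ and
$$W_{m,r}=P\cup N_1\cup\cdots\cup N_n,\qquad P=\pi^{-1}(\Sigma),\quad N_i=M_i\times[-1,1].$$
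The projection $\pi$ and the circle action are defined on $P$, where $\la$ is invariant and $\la(\dd_\theta)=h$.\hfill$\Box$
\end{definition}

For $r=0$, this is the knot surgery of Fintushel and Stern \cite{FS}, performed along $n$ annular fibers of $E$.

\begin{prop}\label{prop:Stein}
The Liouville domain $W_{m,r}$ is deformation equivalent to a Stein domain. Moreover:
\begin{itemize}
\item[(i)] $W_{1,0}$ is contractible, and $W_{2,0}$ is homotopy equivalent to $S^2$;
\item[(ii)] $\pi_1(W_{1,1})\cong\Z$, and $H_2(W_{1,1};\Z)\cong\Z$ is generated by $\dd B_0\times S^1$.
\end{itemize}
\end{prop}

\begin{proof}
We first deform $U$ to a Weinstein domain. Choose complex structures on the fibers of $M\to S^1$, and a function $\rho$ on $M$ which is strictly subharmonic on each fiber, constant on the boundary, and has positive outward derivative there. We take both independent of $\theta$ near $\dd M$. Such a $\rho$ is obtained with a partition of unity in $\theta$. Extend the complex structures to an almost complex structure $J$ on $U$ by letting $J\dd_h$ be a lift of $\dd_\theta$ to $M$, equal to the product lift near $\dd M$. Then
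$$-d(\tfrac12h^2+\delta\rho)\circ J=h\,d\theta+\delta\eta,\qquad\eta=-d\rho\circ J.$$
For small $\delta>0$ the differential of this form tames $J$, so its Liouville field is gradient-like for $\tfrac12h^2+\delta\rho$.

Every convex combination $\eta'$ of $\eta$ and $\la_\theta$ is a Liouville form on the fibers and is pulled back from $F$ near $\dd M\times[-1,1]$. Hence $h\,d\theta+\delta\eta'$ is a Liouville form on $U$ for small $\delta$. The forms $h\,d\theta+\delta\la_\theta$ are Liouville forms for all $\delta\in(0,1]$. This deforms $\la_U$ to $h\,d\theta+\delta\eta$, and a Morse perturbation of the function makes $U$ a Weinstein domain.

By (a) and (b), each backward trajectory of $Z$ in $W_{m,r}$ either enters $U$ or converges to some $o_j$. The points $o_j$ lie on a common level of $f$, and their stable manifolds are invariant disks. Thus, up to deformation, $W_{m,r}$ is obtained from $U$ by attaching $m$ Weinstein $2$-handles along orbits. By Eliashberg's theorem \cite[Theorem 13.5]{CE}, it is deformation equivalent to a Stein domain.

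If $r=0$, then $M$ is the exterior of $K_1\#\cdots\#K_n$ and the orbits are meridians. A meridian normally generates the knot group and generates $H_1(M)$, which gives (i). If $r=1$, killing an orbit kills each $\pi_1(M_i)$ and leaves the infinite cyclic group generated by $\dd B_0$. The orbit has infinite order in $H_1(M)$, so $H_2(W_{1,1})=H_2(M)$. Now $M$ is the exterior of a two-component link, and $H_2(M)$ is freely generated by either boundary torus.
\end{proof}

\subsection{Lagrangian surfaces over curves}\label{ssec:Lagrangians}
For an embedded curve $c\subset\Sigma$, set
$$L_c=\pi^{-1}(c)\cap h^{-1}(0).$$
This is Lagrangian because $\iota_{\dd_\theta}\omega=-dh$. Our curves avoid the circles $\dd B_i$, and meet $\dd\Delta$ and the points $p_j$ only at their endpoints. Near $\dd\Delta$ they follow the projection of $Z|_{\{h=0\}}$, so that $L_c$ is conical with Legendrian boundary. Near $p_j$ we require $q(c)$ to be a ray, so that $L_c$ is a plane $\{y=e^{i\alpha}\bar x\}$ near $o_j$. We use three kinds of curves.

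\begin{itemize}
\item[-] A \emph{vanishing path} joins $\dd\Delta$ to some $p_j$. Then $L_c$ is a disk.
\item[-] A \emph{matching path} joins $p_1$ to $p_2$. Then $L_c$ is a sphere.
\item[-] A \emph{test curve} $e$ avoids the $p_j$. It is either an arc with both ends on $\dd\Delta$, or a closed curve in $\Sigma\cap\Delta_0$ with $\int_e\la_F=0$. Then $L_e$ is an annulus or a torus.
\end{itemize}

Since $\la$ vanishes on the orbits in $\{h=0\}$, all these surfaces are exact. Disks and spheres are simply connected, so an isotopy of vanishing or matching paths which is fixed near $\dd\Delta$ induces a Hamiltonian isotopy.

\section{Floer Homology of the Fibered Lagrangians}\label{sec:Floer}

For a conic bundle over a disk, Khovanov and Seidel \cite{KS} expressed Floer homology through intersection numbers of curves in the base. In this section we show that the regions $N_i$ behave, for this purpose, like punctures in the base. Floer homology is taken over $\Z_2$ and without wrapping, for pairs of exact Lagrangians with disjoint boundaries.

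\subsection{Almost complex structures}\label{ssec:J}
Let $C\subset\Sigma$ be a thin closed collar of $\dd\Sigma$. Let $\xi=\ker\la\cap\ker dh$ be the contact structure on the faces $\{h=\pm1\}$ of $W_{m,r}$.

\begin{lemma}\label{lem:J}
There is an $\omega$-tame almost complex structure $J_0$ on $W_{m,r}$ which preserves $\xi$ and makes $\pi$ holomorphic over $C$.
\end{lemma}

\begin{proof}
Over $C$, choose a complement $H\subset\ker dh$ to $\dd_\theta$ which equals $\xi$ along $\{h=\pm1\}$. Choose also a vector field $\dd_h$ tangent to the fibers of $\pi$ with $dh(\dd_h)=1$. Let $J_0$ be the lift of $i$ on $H$, and set $J_0\dd_h=N\dd_\theta$ for a constant $N>0$. The form $\omega$ is positive on $H$, and $\omega(\dd_\theta,H)=0$. For $w=v+a\dd_h+b\dd_\theta$ with $v\in H$, we therefore have
$$\omega(w,J_0w)\geq C_1|v|^2+Na^2+b^2/N-C_2|v|\big(|a|+|b|/N\big),$$
where $C_1,C_2>0$ do not depend on $N$. This is positive definite for large $N$. The tame complex structures on a symplectic vector space form a contractible space, as do those preserving a given symplectic plane. Hence $J_0$ extends to $W_{m,r}$ as required.
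\end{proof}

Let $c$ and $e$ be curves as in Section \ref{ssec:Lagrangians} with no common endpoint on $\dd\Delta$. Shrink $C$ so that they meet it only in disjoint arcs crossing the collar of $\dd\Delta$. Make $L_c$ and $L_e$ transverse by a small perturbation near their intersection. We use time-dependent tame almost complex structures equal to $J_0$ near $\dd W_{m,r}$.

Floer strips cannot reach $\dd W_{m,r}$. The faces $\{h=\pm1\}$ are strictly $J_0$-convex and disjoint from the Lagrangians. For the other faces, let $C'$ be a half-open collar of $\dd\Delta$ or $\dd B_0$ over which the projection of a strip is holomorphic. Over each component of $C'\setminus(c\cup e)$ this projection is proper and open, and it misses $\dd\Sigma$, so it misses the whole component. The projection is then locally constant over $C'$, and by connectedness it misses $C'$.

Consequently $HF(L_c,L_e)$ is defined, and does not depend on the almost complex structure in the interior. We may in particular choose a structure of contact type along a smooth contact hypersurface just inside $\dd W_{m,r}$. The integrated maximum principle \cite[Lemma 7.2]{AS} keeps all strips inside that hypersurface. Thus $HF(L_c,L_e)$ is the usual Floer homology in the completion, and it does not change when handles are attached away from $\dd L_c\cup\dd L_e$.

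\subsection{Strips avoid the knot exteriors}
From now on we also require the almost complex structure to equal $J_0$ over all of $C$. Transversality can still be achieved, since we are free to perturb near the intersection points. The next lemma is the only place where the knots need to be non-trivial.

\begin{lemma}\label{lem:confine}
Every Floer strip $u$ for the pair $(L_c,L_e)$ is contained in $P$.
\end{lemma}

\begin{proof}
Over the collar of $\dd B_i$, $1\leq i\leq n$, the map $\pi\circ u$ is holomorphic, and so it has countably many critical values. Choose a circle $\delta_i$ in the interior of this collar which is parallel to $\dd B_i$ and avoids them. The preimage under $u$ of $\bigcup_i\pi^{-1}(\delta_i)$ is a finite union of circles in the interior of the strip. Each of them covers some $\delta_i$, and so it does so with non-zero degree.

Suppose that this preimage is non-empty, and let $\zeta$ be an innermost circle, covering $\delta_i$ with degree $d\neq0$. The disk bounded by $\zeta$ is mapped to one side of $\pi^{-1}(\delta_i)$, and crosses none of the hypersurfaces $\pi^{-1}(\delta_j)$.

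The side containing $N_i$ is homotopy equivalent to $M_i$, with $\pi^{-1}(\delta_i)$ corresponding to $\dd M_i$. The loop $u(\zeta)$ is essential in this torus because $d\neq0$. Since $K_i$ is non-trivial, $\pi_1(\dd M_i)$ injects into $\pi_1(M_i)$, so the disk cannot lie on this side. If it lies on the other side, it lies in $P$, and its projection contracts $\delta_i^d$ in $\Sigma$. This is also impossible, as $\delta_i$ is non-trivial in the free group $\pi_1(\Sigma)$. Hence $u$ avoids every $\pi^{-1}(\delta_i)$.
\end{proof}

\subsection{The lower bound}
Let $\widetilde\Sigma$ be the universal cover of $\Sigma$. Note that the points $p_j$ are not removed from $\Sigma$.

\begin{definition}
Let $c$ be a vanishing or matching path, with a lift $\tilde c\subset\widetilde\Sigma$, and let $e$ be a test curve avoiding the endpoints of $c$. We denote by $\sep(c,e)$ the number of components of the preimage of $e$ in $\widetilde\Sigma$ that separate the two endpoints of $\tilde c$.\hfill$\Box$
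\end{definition}

\begin{prop}\label{prop:bound}
We have $\dim HF(L_c,L_e)\geq\sep(c,e)$.
\end{prop}

\begin{proof}
Isotope $c$ to be transverse to $e$. Over each crossing, $L_c$ and $L_e$ meet cleanly along an orbit. A small Morse perturbation turns each such circle into two transverse points. The two points cancel in the ordinary Euler characteristic, so we use twisted coefficients.

Let $R=\Z_2[t^{\pm1}]$, and equip $L_e$ with a local system of free $R$-modules of rank one whose holonomy around the orbits is $t$. Let $CF$ be the resulting Floer complex. It is free over $R$, and $CF/(1+t)$ is the untwisted complex. Orient $c$ and $e$, and orient each Lagrangian by the direction of its curve followed by $\dd_\theta$. This grades $CF$ modulo $2$.

Each crossing lifts to a unique point of $\tilde c$, which lies on a unique component $\tilde e$ of the preimage of $e$. By Lemma \ref{lem:confine}, a Floer strip projects to $\Sigma$. Lift this projection so that one side lies on $\tilde c$. The other side then stays in a small neighborhood of a single component $\tilde e$. Hence
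$$CF=\bigoplus_{\tilde e}CF_{\tilde e}$$
as complexes, where $CF_{\tilde e}$ is generated by the points over $\tilde c\cap\tilde e$.

When the perturbation is small, the action filtration gives a spectral sequence for $H(CF_{\tilde e})$ which starts from the local Floer homologies of the circles; see \cite{Pozniak} and \cite[Section 3]{SeidelKnotted}. These local groups can be computed in the model
$$(\C\times T^*S^1,\ \R\times S^1,\ i\R\times S^1),$$
with a product complex structure. There, the two generators are joined by exactly two strips, whose boundaries on $L_e$ together go once around the circle. The local differential is $1+t$, up to a unit, and the local homology is $R/(1+t)\cong\Z_2$. Identify $c$ with the positively oriented real axis. Then $e$ is the imaginary axis, oriented according to the sign of the crossing. Reversing this orientation changes the parity of the local homology.

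It follows that $H(CF_{\tilde e})$ is finite-dimensional over $\Z_2$, that $1+t$ acts nilpotently on it, and that its Euler characteristic over $\Z_2$ is $\pm\,\tilde c\cdot\tilde e$. If $\tilde e$ separates the endpoints of $\tilde c$, this number is $\pm1$. In that case $H(CF_{\tilde e})\neq0$, and multiplication by $1+t$ is not an isomorphism on it. The long exact sequence for this multiplication gives $H(CF_{\tilde e}/(1+t))\neq0$. Summing over $\tilde e$ proves the inequality.
\end{proof}

\begin{cor}\label{cor:test}
Let $r=0$. Let $c,c'$ be two vanishing paths, or two matching paths, with the same endpoints. If they are not homotopic in $\Sigma$ relative to their endpoints, then there is a test arc $e$ with $L_c\cap L_e=\emptyset$ and $HF(L_{c'},L_e)\neq0$. In particular, $L_c$ and $L_{c'}$ are not Hamiltonian isotopic.
\end{cor}

\begin{proof}
Join the circles $\dd B_i$ to $\dd\Delta$ by disjoint arcs avoiding $c$ and the $p_j$. Let $e_i$ be the frontier of a thin neighborhood of the union of $\dd B_i$ and its arc. The $e_i$ are disjoint test arcs missing $c$, and the component $\Sigma_c$ of their complement which contains $c$ is a disk.

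Lift $c$ and $c'$ from the same initial point. The lifts end at different points, and therefore in different lifts of $\Sigma_c$. The graph dual to the lifts of the $e_i$ is a tree, so one of these lifts separates the endpoints of $\tilde c'$. Now apply Proposition \ref{prop:bound}.
\end{proof}

\section{Symplectomorphisms from Commutators}\label{sec:maps}

In this section $m=1$, and we write $p=p_1$ and $o=o_1$. Let $g_i\in\pi_1(\Sigma,p)$, $1\leq i\leq n$, be standard simple loops around the disks $B_i$. They freely generate a subgroup $F_n$, which is all of $\pi_1(\Sigma,p)$ if $r=0$.

Dragging $p$ along a loop $\gamma$ defines a mapping class $\Push(\gamma)$ of $(\Sigma,p)$ relative to $\dd\Sigma$. We multiply loops in the order which makes $\Push$ a homomorphism. If $c$ is a vanishing path, then $\Push(\gamma)(c)$ is homotopic in $\Sigma$ to $c$ followed by $\gamma$.

\begin{definition}
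A diffeomorphism $\Phi$ of $W_{1,r}$ \emph{realizes} $\gamma\in F_n$ if it is compactly supported in the interior of $P\setminus\{o\}$, commutes with the circle action, preserves $h$, and induces a representative of $\Push(\gamma)$ on the orbit space $\Sigma$ of $P\cap\{h=0\}$.\hfill$\Box$
\end{definition}

Such a map sends $L_c$ to the Lagrangian over the image of $c$. If $\Phi$ and $\Phi'$ realize $\gamma$ and $\gamma'$, then $\Phi\Phi'$ realizes $\gamma\gamma'$ and $\Phi^{-1}$ realizes $\gamma^{-1}$.

\begin{prop}\label{prop:realize}
Every $w\in[F_n,F_n]$ is realized by an exact symplectomorphism of $W_{1,r}$.
\end{prop}

\begin{proof}
We first realize $w$ by a diffeomorphism. For each $i$, choose an isotopy $f_{i,s}$ of $\Sigma$, $s\in[0,1]$, which starts at the identity, is supported in the interior, and drags $p$ along $g_i$. Arrange that it is independent of $s$ near $0$ and $1$, and that $f_{i,1}$ is the identity near $p$. Define a diffeomorphism of $Q=(\Sigma\times[-1,1])\setminus\{(p,0)\}$ by
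$$\psi_i(z,h)=(f_{i,1-|h|}(z),h).$$
There is an open set $V\subset Q$, containing $\dd Q$ and a punctured neighborhood of $(p,0)$, on which every $\psi_i$ is the identity.

The group $H^2(Q;\Z)\cong\Z$ is detected by a small sphere around $(p,0)$. Thus $\psi_i$ preserves the Euler class of the circle bundle $P\setminus\{o\}\to Q$, and it lifts to an equivariant diffeomorphism $\Psi_i$ of $P\setminus\{o\}$. Over $V$, each $\Psi_i$ is multiplication by a function $V\to S^1$, and any two such maps commute.

Write $w$ as a word in the $g_i$, and let $\Psi$ be the same word in the $\Psi_i$. Each generator has total exponent zero in $w$, so $\Psi$ is the identity over $V$. It therefore extends by the identity over $o$ and over the $N_i$, and the extension realizes $w$.

We now correct $\Psi$ by Moser's method. The forms $\la_s=(1-s)\la+s\Psi^*\la$ agree with $\la$ outside the support of $\Psi$. On $P$ they are invariant and satisfy $\la_s(\dd_\theta)=h$. On each level of $h$, the reduced form of $d\la_s$ is a convex combination of $\sigma_h$ and its pullback by an orientation-preserving diffeomorphism. By Lemma \ref{lem:invariant}, every $d\la_s$ is symplectic. Define $X_s$ by
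$$\iota_{X_s}d\la_s=\la-\Psi^*\la.$$
This vector field is invariant, vanishes outside the support of $\Psi$, and satisfies
$$dh(X_s)=d\la_s(X_s,\dd_\theta)=(\la-\Psi^*\la)(\dd_\theta)=0.$$
Its flow $\rho_s$ is thus equivariant, preserves $h$, and induces an isotopy of $\Sigma$ which is fixed near $p$ and $\dd\Sigma$. Also $\frac{d}{ds}\rho_s^*\la_s=d\,\rho_s^*(\la_s(X_s))$. Hence $\Phi=\Psi\circ\rho_1$ realizes $w$, and $\Phi^*\la-\la$ is the differential of a function supported in the interior.
\end{proof}

\section{Proof of the Main Theorems}\label{sec:proofs}

Let $W=W_{1,0}$, which is contractible and Stein by Proposition \ref{prop:Stein}. Fix a vanishing path $c$ and set
$$\La=\dd L_c,\qquad D_\gamma=L_{\Push(\gamma)(c)},\qquad\gamma\in F_n.$$
Each $D_\gamma$ is a Lagrangian disk filling of $\La$, well defined up to Hamiltonian isotopy.

We use one result from topology: a homeomorphism of a compact contractible $4$-manifold which fixes the boundary pointwise is topologically isotopic to the identity relative to the boundary. This is a special case of \cite[Theorem A]{OrsonPowell}. It rests on the pseudo-isotopy theorem of Perron and Quinn, for which see also \cite{GGHKP}.

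\begin{proof}[Proof of Theorem \ref{thm:disks}]
For distinct $\gamma$, the paths $\Push(\gamma)(c)$ are not homotopic in $\Sigma$. Part (i) follows from Corollary \ref{cor:test}.

If $w=\gamma'\gamma^{-1}$ lies in $[F_n,F_n]$, then Proposition \ref{prop:realize} gives a diffeomorphism of $W$ which fixes $\dd W$ and sends $D_\gamma$ to a disk isotopic to $D_{\gamma'}$. This diffeomorphism is topologically isotopic to the identity, which gives (ii).

For (iii), let $\La_z$ be the orbit in $\{h=0\}$ over $z\in\dd\Delta$. These Legendrian knots form a loop $\vartheta$ based at $\La$. The Lagrangian trace of $\vartheta$ in a collar of $\dd W$ is the union of the orbits over a spiral in a collar of $\dd\Delta$. Concatenating $D_\gamma$ with the trace of $\vartheta^k$ therefore adds $k$ turns along $\dd\Delta$ to its vanishing path. Since $n\geq1$, the loop $\dd\Delta$ has infinite order in $\pi_1(\Sigma)$, and Corollary \ref{cor:test} distinguishes the resulting disks.
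\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a free basis of $[F_n,F_n]$, and realize each of its elements by Proposition \ref{prop:realize}. This defines a homomorphism $w\mapsto\Phi_w$ from $[F_n,F_n]$ to $\Symp_c(\widehat W)$ such that $\Phi_w$ realizes $w$ for every $w$. In particular, $\Phi_w(D_1)$ is Hamiltonian isotopic to $D_w$, where $1\in F_n$ is the identity.

Suppose that $\Phi_w$ is isotopic to the identity in $\Symp_c(\widehat W)$. Since $H^1_c(\widehat W;\R)=0$, the isotopy is Hamiltonian. Then $D_w$ and $D_1$ are Hamiltonian isotopic, and Theorem \ref{thm:disks}(i) gives $w=1$. Topological triviality follows from the result quoted above.
\end{proof}

\section{Proofs of the Corollaries and Final Remarks}\label{sec:cors}

\subsection{Lagrangian spheres}
We use the grading argument of Seidel \cite{SeidelGraded}. The knot surgery supplies the two homologous spheres that it needs.

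\begin{proof}[Proof of Corollary \ref{cor:closed} for $g=0$]
Let $X_0=W_{2,0}$. Choose a matching path $c$, and obtain $c'$ from it by dragging $p_1$ around $B_1$ along a loop avoiding $p_2$. The spheres $S=L_c$ and $S'=L_{c'}$ have self-intersection $-2$, so each generates $H_2(X_0;\Z)\cong\Z$. Hence $S\cdot S'=\pm2$ and $HF(S,S')\neq0$. By Corollary \ref{cor:test}, there is an annulus $A=L_e$ with $A\cap S=\emptyset$ and $HF(A,S')\neq0$.

The class $c_1(X_0)$ vanishes on the Lagrangian sphere $S$, and so it vanishes. The Maslov class of $A$ also vanishes. Indeed, the circle action carries any Lagrangian tangent plane of $P$ around a loop. The Maslov index of this loop is constant, as $P$ is connected, and it is zero at a fixed point, where the weights are $(1,-1)$. We may thus grade $S$, $S'$ and $A$.

For a graded Lagrangian sphere $L$ with $HF(S,L)\neq0$ and $HF(A,L)\neq0$, set
$$d(L)=\max\{j:HF^j(S,L)\neq0\}-\max\{j:HF^j(A,L)\neq0\}.$$
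This does not depend on the grading of $L$, so it is an invariant of Hamiltonian isotopy.

Let $\tau$ be the Dehn twist along $S$, supported away from $A$ and graded trivially outside its support. It fixes the graded Lagrangian $A$, and it shifts the grading of $S$ by one \cite[Lemma 5.7]{SeidelGraded}. Thus $HF^*(A,\tau^kS')\cong HF^*(A,S')$, while $HF^*(S,\tau^kS')$ is $HF^*(S,S')$ shifted by $k$. Consequently the numbers $d(\tau^kS')$ are pairwise distinct. Since $\tau^2$ is smoothly isotopic to the identity \cite{SeidelKnotted}, the spheres $\tau^{2k}S'$, $k\in\Z$, have the required properties.
\end{proof}

\subsection{Exact Lagrangian tori}

\begin{proof}[Proof of Corollary \ref{cor:closed} for $g=1$]
Take $n=2$, and consider simple closed curves in $\Sigma\cap\Delta_0$ which separate $B_0\cup B_1$ from $B_2\cup\dd\Delta_0$, oriented counterclockwise. With this orientation $\int_{\dd B_0}\la_F$ is a fixed negative number, $\int_{\dd\Delta_0}\la_F$ is a fixed positive number, and the integrals over $\dd B_1$ and $\dd B_2$ are of order $\e$. For small $\e$, the integral of $\la_F$ over such a curve is therefore negative if it encloses almost none of the area of $\Sigma\cap\Delta_0$, and positive if it encloses almost all of it. Hence some such curve $e$ is a test curve.

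Let $T=L_e\subset W_{1,1}$. Since $\dd B_1\times S^1$ bounds $M_1$, the torus $T$ is homologous to $\dd B_0\times S^1$. Choose a vanishing path $c$ disjoint from $e$. Obtain $X_1$ from $W_{1,1}$ by attaching a Weinstein $2$-handle along a Legendrian knot which is disjoint from $\dd L_c$ and generates $\pi_1(W_{1,1})\cong\Z$. By Proposition \ref{prop:Stein}, the domain $X_1$ is Stein and simply connected, and $H_2(X_1;\Z)\cong\Z$ is generated by $T$. Thus $X_1$ is homotopy equivalent to $S^2$. Its intersection form is zero, so it contains no Lagrangian sphere.

Choose $g_2$ disjoint from $e$ and $g_1$ crossing $e$ twice. Let $\Phi$ be an exact symplectomorphism realizing $w=[g_1,g_2]$, extended by the identity to $X_1$, and set $T_k=\Phi^{-k}(T)$ for $k\geq0$. These are exact Lagrangian tori.

The curve $e$ cuts $\Sigma$ into two pairs of pants, and splits $\pi_1(\Sigma)$ as an amalgamated product over $\langle e\rangle$. The elements $g_1$ and $g_2$ lie in different factors, and neither lies in $\langle e\rangle$. Hence $w^k$ is a reduced word with $2k$ syllables $g_1^{\pm1}$. In the Bass--Serre tree, it moves the vertex of the outer pair of pants a distance $4k$. This says that $\sep(\Push(w^k)(c),e)=4k$. By Proposition \ref{prop:bound} and Section \ref{ssec:J}, in $X_1$ we have
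$$\dim HF(L_c,T_k)=\dim HF(\Phi^k(L_c),T)\geq4k.$$
If two of the $T_k$ were Hamiltonian isotopic, the sequence of their Hamiltonian isotopy classes would be periodic, contradicting this inequality.

Finally, let $T^s=\pi^{-1}(e)\cap h^{-1}(s)$. For $s$ close to $1$, the map $\Phi$ is the identity on $T^s$. The families $T^s$ and $\Phi^{-k}(T^s)$ therefore combine into a smooth isotopy from $T$ to $T_k$.
\end{proof}

\subsection{Other Stein surfaces}

\begin{proof}[Proof of Corollary \ref{cor:universal}]
Let $X$ be the boundary connected sum of the given domain with $W(K_1,K_2)$, formed with a Weinstein $1$-handle attached to the face $\{h=1\}$. As $W(K_1,K_2)$ is contractible, $X$ deformation retracts to the given domain. The maps $\Phi_w$ and their topological isotopies extend by the identity. By Section \ref{ssec:J}, the Floer groups in Corollary \ref{cor:test} are the same in $X$. Hence, for $w\neq1$, the disks $D_1$ and $\Phi_w(D_1)$ are not Hamiltonian isotopic in $\widehat X$. A compactly supported symplectic isotopy from $\Phi_w$ to the identity would join them by a compactly supported Lagrangian isotopy of disks, and any such isotopy is Hamiltonian.
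\end{proof}

\subsection{Final remarks}\label{ssec:remarks}

\begin{remark}
If all the $K_i$ are unknots, the construction still makes sense and $W$ is the standard ball. The maps $\Phi_w$ are then symplectically isotopic to the identity by \cite{Gromov}. What fails in the proof is Lemma \ref{lem:confine}.\hfill$\Box$
\end{remark}

\begin{remark}
Consider the composition $[F_n,F_n]\to\pi_0\Diff_c(\widehat W)$, for $n\geq2$. If it is injective, then a compact contractible $4$-manifold carries a free group of infinite rank of exotic diffeomorphisms; compare \cite{KMT}. If it is not injective, its kernel is an infinite group of smoothly trivial symplectic mapping classes, and $\La$ has infinitely many smoothly isotopic disk fillings that are pairwise not Hamiltonian isotopic. It would be interesting to know which alternative holds.\hfill$\Box$
\end{remark}

\end{document}
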